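\documentclass[12pt]{article}
\usepackage{amsthm,amssymb,amsmath}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{The Ising field theory in a complex magnetic field: the metastable free energy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

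\begin{abstract}
We show that the free energy of the planar Ising model, in the scaling limit below the critical temperature, continues analytically in the magnetic field around the first order transition and past the negative real axis. There it has an imaginary part that is exponentially small and not identically zero. The transition is thus a branch point, as conjectured by Langer.
\end{abstract}

\section{Introduction}

We study the Ising model on the square lattice, with the Boltzmann weight
\begin{equation}\label{e.ising}
\exp\Big\{\beta\sum_{x\sim y}\sigma_x\sigma_y+h\sum_x\sigma_x\Big\},\qquad \sigma_x=\pm1,
\end{equation}
for $\beta>\beta_c=\frac12\log(1+\sqrt2)$. Let $P(\beta,h)$ be the infinite volume limit of the logarithm of the partition function per spin. Up to a constant factor, this is the free energy. By the Lee--Yang theorem, $P$ is holomorphic in the half-plane $\re h>0$, and $h=0$ is a point of first order transition.

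In mean field theory, the free energy continues analytically through $h=0$, and the continuation describes the metastable phase. Andreev \cite{andreev}, Fisher \cite{fisher} and Langer \cite{langer} argued that, for short range forces, large droplets of the opposite phase produce a singularity at $h=0$. Langer conjectured that this singularity is a branch point: one can go \emph{around} it to negative $h$, and the continuation has an exponentially small imaginary part there, which measures the rate of nucleation. The theory of false vacuum decay \cite{callan} rests on the same picture.

The presence of a singularity was proved at very low temperatures by Isakov \cite{isakov}, and for general two-phase lattice models by Friedli and Pfister \cite{fp}. Schonmann and Shlosman \cite{ss} related the metastable states of the Glauber dynamics to $C^\infty$ continuations in $h$. These results do not say whether the singularity can be circumvented; see \cite{penrose,pfister} for discussions of this question. For the scaling limit of \eqref{e.ising}, the Ising field theory, Langer's continuation is part of the ``standard analyticity'' assumed by Fonseca and Zamolodchikov \cite{fz}, who tested it numerically. As far as we know, no continuation across the imaginary axis near $h=0$ has been proved, either on the lattice or in the scaling limit. We prove the conjectured branching in the scaling limit.

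\subsubsection*{The scaling function}

Put $\eps=2(\beta-\beta_c)$. The correlation length is of order $\eps^{-1}$, and the spontaneous magnetization is given by the Onsager--Yang formula
\[
M=M(\eps)=\big(1-\sinh^{-4}(2\beta)\big)^{1/8}.
\]
This expression is holomorphic for small $\eps$ with $\re\eps>0$, and $|M|$ is comparable to $|\eps|^{1/8}$. The free energy of the Ising field theory in the ordered phase is
\begin{equation}\label{e.F}
F(\xi)=\lim_{\eps\downarrow0}\frac{1}{\eps^2}\Big[P\Big(\beta,\frac{\eps^2\xi}{M}\Big)-P(\beta,0)\Big],\qquad \xi>0.
\end{equation}
Up to normalization, it is the low temperature scaling function of \cite{fz}. The existence of the limit is checked in Lemma~\ref{l.exist}.

\subsection*{The main result}

All sectors below lie on the Riemann surface of the logarithm.

\begin{theorem}\label{t.main}
There are real numbers $a_j$, with $a_0=0$ and $a_1=1$, such that the following holds. For every $\Theta<3\pi/2$ there exist $r,C>0$ such that $F$ extends holomorphically to the sector $\{0<|\xi|<r,\ |\arg\xi|<\Theta\}$, and in this sector
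\begin{equation}\label{e.gevrey}
\Big|F(\xi)-\sum_{j<k}a_j\xi^j\Big|\le C^{k+1}k!\,|\xi|^k,\qquad k\ge0.
\end{equation}
\end{theorem}

In particular, the metastable free energies $F(e^{\pm i\pi}\xi)$ exist for small $\xi>0$, and they are complex conjugate. By Watson's theorem \cite{hardy}, $F$ is the Borel sum of $\sum a_j\xi^j$ near the origin, and the Borel transform has no singularities off the negative real axis. Both the stable and the metastable free energy are therefore determined by the derivatives at zero field.

\subsubsection*{The imaginary part on the metastable branch}

The second result shows that the two continuations differ, and identifies the scale of the difference.

\begin{theorem}\label{t.cut}
We have
\[
-\infty<\limsup_{\xi\downarrow0}\ \xi\log\big|\im F(e^{i\pi}\xi)\big|<0.
\]
In particular, the origin is a branch point of $F$, and the series $\sum a_j\xi^j$ diverges.
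\end{theorem}

Droplet theory predicts more, namely $|\im F(e^{i\pi}\xi)|\sim(\xi/2\pi)e^{-2\pi/\xi}$ in our normalization \cite{voloshin,fz}. We do not obtain the constant $2\pi$ or the prefactor. Our results concern a neighborhood of the transition, whereas \cite{fz} assumes analyticity for all $|\xi|$, and we make no claim about continuation in $h$ at a fixed lattice temperature.

\subsubsection*{The complex scaling approach}

The starting point is an idea of Gu, Komorowski and Ryzhik \cite{gkr}. They compute an average Schr\"odinger wave function by multiplying the path in a Feynman--Kac formula by a scale factor. The resulting identity is verified for real factors and then continued to the factor $\sqrt i$. The main work is to control the complex expression as the ultraviolet cutoff is removed, after an explicit divergent factor has been extracted. Complex dilations also have a long history in spectral theory and in constructive field theory, see e.g.\ \cite{ems}.

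We apply this idea to the interfaces of the Ising model. Let $\ell$ be a large unit of length, and put $\eps=m/\ell$ and $u=\ell^2M\tanh h$. For real $m$ and $u$, the pressure of an $\ell\times\ell$ block tends to $m^2F(u/m^2)$, so the mass $m$ acts as a scale factor. A droplet of radius $R\ell$ has a weight of roughly
\[
\exp\{-4\pi mR-2\pi uR^2\},
\]
which is small as long as $\re m>0$ and $\re u>0$. For such values, $u/m^2$ covers the sector $|\arg\xi|<3\pi/2$. The direction $m=\sqrt i$ is the first one that brings the negative axis to the boundary of the accessible region, and we need to go beyond it.

A complex $m$ is a complex temperature close to the critical one, where neither positivity nor the Peierls argument is available. We use instead the Kac--Ward operator, whose norm was computed in \cite{klm,lis}. The key estimate is a bound on its resolvent that is uniform in the number and the positions of the inserted spins. Its proof uses the square of a fermionic function, as in Smirnov's work \cite{smirnov}. A random walk expansion in the style of \cite{balaban} then gives a contour model on the scale $\ell$, to which we apply the Pirogov--Sinai argument in the form developed in \cite{zahradnik,bi}.

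Section~\ref{s.kw} contains the Kac--Ward representation and the resolvent bound, and Section~\ref{s.contour} the contour model. Theorem~\ref{t.main} is proved in Section~\ref{s.limit}, and Theorem~\ref{t.cut} in Section~\ref{s.cut}. The known results that we use are collected in the appendix.

We fix $\theta\in(0,\pi/2)$. The notation $a\les b$ means $a\le Cb$, and constants $c,C$ depend only on $\theta$ unless stated otherwise. We write $\|\cdot\|_{\mathcal S_p}$ for the Schatten norms, $\sigma_A=\prod_{x\in A}\sigma_x$, and $\la\cdot\ra_\T$, $\la\cdot\ra^+$ for the zero field expectations on a torus and in the plus state.

\section{A Kac--Ward formula for the partition function}\label{s.kw}

We place the spins on the faces of $\Z^2$ or of a square torus $\T$. The edges separating unequal spins form an even subgraph $\partial\sigma$. A \emph{connection} $s$ is a function from the edges to $\{\pm1\}$, and $s(c)$ is its product over a set of edges $c$. The \emph{flux} $A(s)$ is the set of faces around which the product is $-1$. A gauge transformation multiplies $s(v,v')$ by $\eta(v)\eta(v')$, where $\eta=\pm1$, and $[s]$ is the gauge class of $s$. On a square or on the plane, the flux determines the class. On the torus, a set of even cardinality is the flux of four classes, and a set of odd cardinality of none.

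Let $e_j=i^j$, $j\in\Z_4$, be the lattice directions, and let $S_j\varphi(v)=s(v,v+e_j)\varphi(v+e_j)$. These operators are unitary, and $S_{j+2}=S_j^{-1}$. The critical Kac--Ward operator acts on $\C^4$-valued functions of the vertices by
\[
(K^sf)_j=(\sqrt2-1)\,S_j\big(f_j+e^{i\pi/4}f_{j+1}+e^{-i\pi/4}f_{j-1}\big).
\]
The circulant matrix in the brackets has the eigenvectors $(i^{qj})_j$, with the eigenvalues $1+\sqrt2$ for $q=0,-1$ and $1-\sqrt2$ for $q=1,2$. If $\Pi$ is the orthogonal projection onto the first two, then
\begin{equation}\label{e.K}
K^s=S\big(\Pi-\kappa(1-\Pi)\big),\qquad S=\mathrm{diag}(S_j),\quad \kappa=(\sqrt2-1)^2.
\end{equation}
Thus $\|K^s\|\le1$ for every $s$. On the torus, for $z=e^{-\eps}$ with $\re\eps>0$ and for $t\in\C$, we may therefore define
\[
\Phi(s)=\tfrac12\Tr\log(1-zK^s)-\tfrac12\Tr\log(1-zK^1),\qquad
\Xi=\tfrac12\sum_{[s]}t^{|A(s)|}e^{\Phi(s)},
\]
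where $K^1$ corresponds to $s\equiv1$.

\begin{proposition}\label{p.kw}
For $\eps>0$, the numbers $e^{\Phi(s)}$ are positive, and
\begin{equation}\label{e.corr}
\la\sigma_A\ra_\T=\sum_{[s]:A(s)=A}e^{\Phi(s)}\Big/\sum_{[s]:A(s)=\emptyset}e^{\Phi(s)},
\qquad
\frac{\Xi}{\Xi|_{t=0}}=\Big\la\prod_x(1+t\sigma_x)\Big\ra_\T.
\end{equation}
\end{proposition}

\begin{proof}
For every even subgraph $c$ and every set of faces $A$,
\begin{equation}\label{e.dual}
\tfrac12\sum_{[s]:A(s)=A}s(c)=\sum_{\sigma:\,\partial\sigma=c}\sigma_A.
\end{equation}
Indeed, both sides vanish if $|A|$ is odd or $c$ is not a boundary, and otherwise $s(\partial\sigma)=\sigma_A$. The Kac--Ward formula on the torus \cite{cimasoni} states that
\[
\det(1-zK^s)=\Big(\sum_{c\ \mathrm{even}}\pm\,s(c)\,e^{-2\beta|c|}\Big)^2,\qquad e^{-2\beta}=(\sqrt2-1)z.
\]
The sign depends only on the homology class of $c$ modulo $2$, and it is $+$ for boundaries. The sum is a real polynomial in $z$ with constant term $1$ and no zeros in $|z|<1$. Hence it equals $\exp\{\frac12\Tr\log(1-zK^s)\}$, and it is positive for $0<z<1$. Summing over $[s]$ and using \eqref{e.dual} gives \eqref{e.corr}.
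\end{proof}

We next estimate the kernel of $G^s=(1-zK^s)^{-1}$ on the plane.

\begin{proposition}\label{p.green}
Let $|z|<1$ and $|1-z|\les1-|z|$. Let $s$ be a connection on $\Z^2$ with finite flux $A$, and put $d_v=1+\mathrm{dist}(v,A)$. Then
\begin{equation}\label{e.green}
|G^s(v,v')|\les\frac1{1+|v-v'|}+\frac1{\sqrt{d_vd_{v'}}},\qquad
|G^s(v,v)-G^1(v,v)|\les\frac1{d_v}.
\end{equation}
\end{proposition}

The proof rests on the following local bound.

\begin{lemma}\label{l.local}
Under the same assumptions, $\|1_UG^s1_{U'}\|\les\sqrt{dd'}$ for any two discs $U,U'$ of radii $d,d'\ge1$.
\end{lemma}

We shall use twice a standard fact. If a $2\pi$-periodic function of $p\in[-\pi,\pi]^2$ is smooth away from $0$, and its derivatives of order $k\le2$ are $O(|p|^{-1-k})$, then its Fourier coefficients are $O((1+|v|)^{-1})$. To see this, cut smoothly at $|p|=1/|v|$ and integrate by parts twice in the outer region.

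\begin{proof}[Proof of Lemma~\ref{l.local}]
Let $g$ be supported in $U'$, and let $f=G^sg$. Put $Q=\|1_{U''}f\|\,\|g\|$, where $U''$ is $U'$ with the radius increased by $1$. It suffices to show that
\begin{equation}\label{e.goal}
\|1_Uf\|^2\les dQ
\end{equation}
for every disc $U$ of radius $d\ge1$, because the choice $U=U''$ then gives $Q\les d'\|g\|^2$.

Write $f_j=a+i^{-j}b+r_j$, with scalar functions $a,b$ and $r=(1-\Pi)f$. Taking norms in $zK^sf=f-g$ and using \eqref{e.K}, we get
\begin{equation}\label{e.energy}
(1-|z|^2)\|f\|^2+|z|^2(1-\kappa^2)\|r\|^2+\|g\|^2=2\re\la f,g\ra\le2Q.
\end{equation}
Thus $|1-z|\|f\|^2+\|r\|^2+\|g\|^2\les Q$. Let $D_j=S_j^{-1}-1$, and let
\[
g'=S^{-1}(1-K^s)f=S^{-1}\big(g-(1-z)K^sf\big).
\]
Then $\|g'\|^2+\sum_v|f(v)||g'(v)|\les Q$, and \eqref{e.K} reads
\begin{equation}\label{e.dirac0}
D_jf_j+(1+\kappa)r_j=g_j'.
\end{equation}
It follows that $\|D_j(a+i^{-j}b)\|^2\les Q$. Since $D_{j+2}=-S_jD_j$, the same holds with $-b$ in place of $b$. Therefore
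\begin{equation}\label{e.grad}
\|D_ja\|^2+\|D_jb\|^2\les Q.
\end{equation}
We sum \eqref{e.dirac0} over $j$, using $\sum_jr_j=0$ and $D_j+D_{j+2}=-D_jD_{j+2}$. This gives
\begin{equation}\label{e.dirac}
\sum_jD_j(i^{-j}b+\omega_j)=\sum_jg_j',\qquad \omega_j=r_j-\tfrac12D_{j+2}a,\qquad\|\omega_j\|^2\les Q.
\end{equation}

Let $D_j^1$ be the ordinary difference operator, corresponding to $s\equiv1$. Since $s^2=1$, we have $D^1_j(\varphi\psi)=\varphi D_j\psi+(D_j\varphi)S_j^{-1}\psi$. Multiplying \eqref{e.dirac} by $b$, without complex conjugation, we obtain an equation whose left side does not involve the connection:
\[
\sum_jD_j^1\big(\tfrac12i^{-j}b^2+b\,\omega_j\big)=\mu,\qquad
\mu=\sum_j\Big(bg_j'+\tfrac12i^{-j}(D_jb)^2+(D_jb)S_j^{-1}\omega_j\Big).
\]
Here $\|\mu\|_{\ell^1}\les Q$ and $\|b\,\omega_j\|+\|D_j^1(b^2)\|\les\|b\|_\infty Q^{1/2}$. The symbol of $\sum_ji^{-j}D_j^1$ is $-2i(\sin p_1-i\sin p_2)$, whose modulus is comparable to $|p|$ for $|p|\le1$. We invert this symbol under a smooth cutoff to $|p|\le1$, and control the remaining frequencies of $b^2$ by $D^1_j(b^2)$. The result is
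\[
|b|^2\les(1+|\cdot|)^{-1}*|\mu|+|E|,\qquad\|E\|\les\|b\|_\infty Q^{1/2}.
\]
Taking the supremum gives $\|b\|_\infty^2\les Q$, and hence $\|E\|\les Q$. Summing over $U$ now gives $\|1_Ub\|^2\les dQ$. The function $a$ is treated in the same way, by summing \eqref{e.dirac0} against $i^j$ and using $\sum_ji^jr_j=0$. This proves \eqref{e.goal}.
\end{proof}

\subsubsection*{Proof of Proposition~\ref{p.green}}

We begin with $s\equiv1$. Let $K(p)$ be the symbol of $K^1$, let $f\in\C^4$ be a unit vector, and let $g=(1-K(p))f$. The computations \eqref{e.energy}--\eqref{e.dirac} apply to a single Fourier mode with $z=1$, and give
\[
|r|^2+|p|^2(|a|^2+|b|^2)\les|g|,\qquad
(|\sin p_1|+|\sin p_2|)(|a|+|b|)\les|g|+|p||g|^{1/2}.
\]
If $|g|$ is small, the first inequality shows that $|a|+|b|\gtrsim1$ and that $p$ is small, and the second that $|p|\les|g|$. So $|p|\les|g|$ in all cases. Since $|1-z|\les1-|z|\le|(1-zK(p))f|$, we conclude that $\|(1-zK(p))^{-1}\|\les|p|^{-1}$. The bounds on the derivatives follow by differentiating the inverse, and therefore $|G^1(v,v')|\les(1+|v-v'|)^{-1}$.

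Now let $A\neq\emptyset$. If $d_v\ge100$, choose a gauge with $s=1$ on the disc of radius $d_v/2$ around $v$. Let $\eta$ be a cutoff with Lipschitz constant $O(1/d_v)$, equal to $1$ within distance $d_v/8$ of $v$ and to $0$ beyond distance $d_v/4$. Then
\[
G^s\delta_v=P_v+G^sE_v,\qquad P_v=\eta G^1\delta_v,\quad E_v=z[K^1,\eta]G^1\delta_v.
\]
The matrix-valued functions $P_v,E_v$ are supported within distance $d_v/2$ of $v$. In any gauge they satisfy
\[
|P_v(v')|\les(1+|v-v'|)^{-1},\qquad P_v(v)=G^1(v,v)+O(1/d_v),\qquad |E_v|\les d_v^{-2}.
\]
For $d_v<100$ the same properties hold with $P_v=0$ and $E_v=\delta_v$. The rows of $G^s$ have an analogous decomposition $P_v'+E_v'G^s$, so that
\[
G^s(v,v')=P_{v'}(v)+P_v'E_{v'}+E_v'G^sE_{v'}.
\]
The second term vanishes unless $|v-v'|\le(d_v+d_{v'})/2$. In that case $d_v$ and $d_{v'}$ are comparable, and the term is $O(1/d_v)$. The third term is $O((d_vd_{v'})^{-1/2})$ by Lemma~\ref{l.local}. This proves \eqref{e.green}. \qed

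\medskip
At most $C|A|d^2$ vertices have $d_v\le d$. Hence, for any set $U$ of vertices,
\begin{equation}\label{e.sumd}
\sum_{v\in U}\frac1{d_v}\les\sqrt{|A||U|}.
\end{equation}

\section{The contour representation at complex mass}\label{s.contour}

We divide the plane into closed squares of integer side $\ell$, called \emph{blocks}, and let $\T$ consist of $N\times N$ blocks. Both $\ell$ and $N$ are large. For a union of blocks $\gamma$, we write $|\gamma|$ for their number. The \emph{diameter} of $\gamma$ is the side, counted in blocks, of the smallest square containing it. We set
\[
\eps=\frac m\ell,\qquad t=\frac{u}{\ell^2M(\eps)},\qquad
m\in\cM=\{L<|m|<2L,\ |\arg m|<\theta\},
\]
and regard $\Xi=\Xi(u)$ as a function of $u$. Let $\tau$ be the large absolute constant fixed in the appendix.

\begin{proposition}\label{p.contour}
There exist $L,u_0>0$, depending only on $\theta$, such that for $m\in\cM$ and $|u|\le u_0$,
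\begin{equation}\label{e.contour}
\Xi(u)=\sum_X\ \sum_{\sigma:\,\partial\sigma\subset X}\ \prod_{\gamma}\rho(\gamma,\sigma;u).
\end{equation}
Here $X$ runs over the unions of blocks, and $\gamma$ over the connected components of $X$. The weights are holomorphic in $(m,u)$ and have the following properties.
\begin{itemize}
\item[(i)] $|\rho(\gamma,\sigma;u)|\le e^{-\tau|\gamma|}$ and $\rho(\gamma,-\sigma;u)=\rho(\gamma,\sigma;-u)$.
\item[(ii)] The weight depends on $\sigma$ only through $\sigma|_\gamma$ and $\partial\sigma\cap\gamma$. It vanishes unless $\partial\sigma\cap\gamma$ belongs to a given list of at most $16^{|\gamma|}$ even subgraphs.
\item[(iii)] For diameters less than $N/2$, the weights and the lists are invariant under block translations and do not depend on $N$.
\end{itemize}
\end{proposition}

\subsubsection*{The random walk expansion}

For a block $B$, let $B^*$ be the $3\times3$ square of blocks centered at $B$. Choose functions $\chi_B$, translates of one another, with $\sum_B\chi_B^2=1$, Lipschitz constant $O(1/\ell)$, and support within distance $\ell/2$ of $B$. Given a connection $s$ on the plane or on the torus, extend its restriction to $B^*$ to a connection on the plane with no flux outside $B^*$. Let $G_B$ be the resolvent of this extension.

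We use the values $z=e^{-(m+r)/\ell}$, $r\ge0$, which satisfy the hypothesis of Proposition~\ref{p.green}. Until $L$ is fixed below, constants do not depend on $L$. We have
\[
(1-zK^s)\sum_B\chi_BG_B\chi_B=1-\sum_BR_B,\qquad R_B=z[K^s,\chi_B]G_B\chi_B,
\]
and $\|R_B\|\les|z|/(\ell(1-|z|))\les(L+r)^{-1}$. For large $L$ it follows that
\begin{equation}\label{e.rw}
G^s=\sum_wW_w^s,\qquad W_w^s=\chi_{B_0}G_{B_0}\chi_{B_0}R_{B_1}\cdots R_{B_k}.
\end{equation}
The sum is over walks $w=(B_0,\dots,B_k)$, $k\ge0$, whose steps are at most two blocks in each coordinate. The connected set $[w]=\bigcup_iB_i^*$ lies in the square $Q_w$ of side $4k+3$ centered at $B_0$. We call $w$ \emph{long} if $k\ge8$, and \emph{short} otherwise.

On the torus, expanding in powers of $z$ shows that $\Phi(s)=-(2\ell)^{-1}\int_0^\infty\Tr(G^s-G^1)\,dr$. Hence
\[
\Phi(s)=\sum_w\Phi_w(s),\qquad\Phi_w(s)=-\frac1{2\ell}\int_0^\infty\Tr(W_w^s-W_w^1)\,dr.
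\]
Each integral converges, since the integrand is $O(|z|)$ at fixed $\ell$. The term $\Phi_w$ also makes sense on the plane. It is holomorphic in $m$, gauge invariant, and depends only on the restriction of $s$ to $[w]$. If $4k+3<N$, it is therefore a function of $A(s)\cap Q_w$, and it vanishes when this set is empty.

\begin{lemma}\label{l.long}
For a long walk of length $k$, with $n_w=|A(s)\cap[w]|$, we have
\[
\|W_w^s\|_{\mathcal S_1}\le C^k\ell\,(L+r)^{3-k}(1+n_w),\qquad
|\Phi_w(s)|\le\lambda^k(1+n_w),\quad\lambda=C/\sqrt L.
\]
\end{lemma}

\begin{proof}
Let $n=|A(s)\cap B^*|$. Split $1_{B^*}G_B1_{B^*}=T_1+T_2$, where the kernels of $T_1$ and $T_2$ are bounded by the two terms in the first estimate of \eqref{e.green}. The kernel of $T_1^*T_1$ is $O(\log\frac{C\ell}{1+|v-v'|})$, so $\|T_1\|_{\mathcal S_4}\les\ell$. By \eqref{e.sumd}, $\|T_2\|_{\mathcal S_2}^2\les\ell^2n$, and also $\|T_2\|\le\|G_B\|+\|T_1\|\les\ell$. Consequently
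\[
\|1_{B^*}G_B1_{B^*}\|_{\mathcal S_4}\les\ell(1+n)^{1/4},\qquad\|R_B\|_{\mathcal S_4}\les(1+n)^{1/4}.
\]
We use these bounds for the first four factors of $W_w^s$ and the operator norm for the others. This gives the first estimate. The second follows by integration, since $k-4\ge k/2$.
\end{proof}

We now fix $L$ so large that, for every block $B$,
\begin{equation}\label{e.L}
\sum_{w\ \mathrm{long}:\ B\subset[w]}e^{(\tau+3)|[w]|+k}\lambda^k\le1.
\end{equation}
If $\Phi_w(s)\ne0$, then either $Q_w$ meets $A(s)$ or $4k+3\ge N$. For a given length $k$, this leaves $O(k^2(1+|A(s)|))$ possible initial blocks. Thus \eqref{e.L} implies
\begin{equation}\label{e.longsum}
\sum_{w\ \mathrm{long}}|\Phi_w(s)|\les1+|A(s)|,\qquad\Xi(0)=2+O(e^{-cN}).
\end{equation}
For real $m$ and faces $x,y$ at distance $R\ell$ with $R\ge100$, it also implies
\begin{equation}\label{e.two}
\la\sigma_x\sigma_y\ra_\T=M^2\big(1+O(e^{-cR})\big).
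\end{equation}
Indeed, the walks with $k\ge R/10$ contribute $O(e^{-cR})$ to the exponents in \eqref{e.corr}. For the other walks, $Q_w$ contains at most one of the two faces. Hence $\log\la\sigma_x\sigma_y\ra_\T=a(x)+a(y)+O(e^{-cR})$, where $a(x)$ is the sum of all $\re\Phi_w$ for a planar connection with flux $\{x\}$. The function $a$ is $\ell\Z^2$-periodic. Letting $N\to\infty$, and then $y\to\infty$ within its class modulo $\ell\Z^2$, we find $a(x)+a(y)=2\log M$.

\subsubsection*{The short walks and the renormalization}

The sum of $\Phi_w$ over the short walks is a local function $\Psi(A)$ of the flux, and it is defined for every set of faces $A$. Let $B^{**}$ be the $33\times33$ square of blocks centered at $B$, and let $\cN(A)$ be the union of the $B^{**}$ over the blocks containing a face of $A$. Then
\begin{equation}\label{e.add}
\Psi(A\cup A')=\Psi(A)+\Psi(A')\quad\text{if }\cN(A)\cap\cN(A')=\emptyset.
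\end{equation}
The ultraviolet divergence is contained in $\Psi$. The next lemma shows that it is no worse at complex mass than at real mass. For $x\in A$, put $\ell_x=\min\{\ell,\mathrm{dist}(x,A\setminus\{x\})\}$, with Euclidean distances between the centers of the faces.

\begin{lemma}\label{l.short}
For $m\in\cM$ we have $|e^{\Psi(A)}|\le\prod_{x\in A}C\ell_x^{-1/8}$. Moreover, for every union of blocks $\gamma$,
\begin{equation}\label{e.sumA}
\sum_{A\subset\gamma,\ |A|=n}\ \prod_{x\in A}\Big(\frac{\ell}{\ell_x}\Big)^{1/8}\le\frac{(C\ell^2)^n}{n!}\big(|\gamma|+\sqrt{n|\gamma|}\big)^n.
\end{equation}
\end{lemma}

\begin{proof}
Lifting $A$ to the torus of side $2N$ multiplies $\Psi$ by four, so we may assume that $|A|$ is even and nonzero. For real $m$, \eqref{e.corr} and \eqref{e.longsum} give $|e^{\Psi(A)}|\le C^{|A|}\la\sigma_A\ra_\T$, and the bound follows from \eqref{e.onsager}. It therefore suffices to show that $|\partial_m\Psi(A)|\les|A|$ in $\cM$. We have
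\[
\partial_m\Psi(A)=\frac1{2\ell}\sum_B\ \sum_{w\ \mathrm{short}}\Tr\big[1_B(W_w^s-W_w^1)\big]\Big|_{r=0},
\]
where $A(s)=A$ and the indicators are those of half-open blocks. The term of a block $B$ depends only on $A\cap B^{**}$, and vanishes if this set is empty. We may compute it with a planar connection of flux $A\cap B^{**}$. By \eqref{e.rw}, the sum over the short walks is then the full resolvent minus the sum over the long walks. The second estimate in \eqref{e.green}, together with \eqref{e.sumd} and Lemma~\ref{l.long}, bounds the term by $C\ell|A\cap B^{**}|$. Summing over $B$ proves the first claim.

For \eqref{e.sumA}, order the faces as $x_1,\dots,x_n$, and let $\ell_j'$ be the minimum of $\ell$ and the distance from $x_j$ to the earlier faces. If $x_j$ is a nearest neighbor of $x_i$, then $\ell_{x_i}\ge\ell'_{\max(i,j)}$. A point in the plane is a nearest neighbor of at most six others. Hence the product is at most $\prod_j(\ell/\ell_j')^{7/8}\le\prod_j\ell/\ell_j'$. We sum over $x_n,\dots,x_1$ in turn, using the argument of \eqref{e.sumd}.
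\end{proof}

\subsubsection*{Proof of Proposition~\ref{p.contour}}

We expand
\[
e^{\Phi(s)}=e^{\Psi(A(s))}\sum_{\cW}\prod_{w\in\cW}\big(e^{\Phi_w(s)}-1\big),
\]
where $\cW$ runs over the finite sets of long walks. Write $[\cW]=\bigcup_{w\in\cW}[w]$, and group the terms according to $X=\cN(A(s))\cup[\cW]$. With $A_\gamma=A(s)\cap\gamma$, \eqref{e.add} gives
\[
t^{|A(s)|}e^{\Phi(s)}=\sum_{X\supset A(s)}\prod_\gamma g_\gamma(s),\qquad
g_\gamma(s)=t^{|A_\gamma|}e^{\Psi(A_\gamma)}\sum_{\cW:\ \cN(A_\gamma)\cup[\cW]=\gamma}\ \prod_{w\in\cW}\big(e^{\Phi_w(s)}-1\big).
\]
In the last sum, $|\gamma|\le33^2|A_\gamma|+\sum_{w\in\cW}|[w]|$. Using Lemma~\ref{l.long}, \eqref{e.L}, and the inequality $1+a(e^y-1)\le e^{ay}$ for $a\ge1$, $y\ge0$, we get
\[
\sum_{\cW:\,[\cW]\subset\gamma}\ \prod_{w\in\cW}e^{(\tau+3)|[w]|}\big|e^{\Phi_w(s)}-1\big|\le e^{|\gamma|+|A_\gamma|}.
\]
Since $|t|\les|u|\ell^{-15/8}$, Lemma~\ref{l.short} yields
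\begin{equation}\label{e.g}
|g_\gamma(s)|\le e^{-(\tau+2)|\gamma|}\prod_{x\in A_\gamma}\frac{C|u|}{\ell^2}\Big(\frac\ell{\ell_x}\Big)^{1/8}.
\end{equation}

The function $g_\gamma$ depends only on the gauge class of $s$ on $\gamma$. Choose one even subgraph $c$ in each class of $H_1(\gamma;\Z_2)$, in a translation invariant way when the diameter is less than $N/2$. There are at most $16^{|\gamma|}$ classes, because the blocks of $\gamma$ have at most $4|\gamma|$ sides. The gauge classes on $\gamma$ with a given flux $A$ form an affine space over $H^1(\gamma;\Z_2)$, on which the functions $s(c)$ are an orthonormal basis. Thus
\[
g_\gamma(s)=\sum_c\widehat g_\gamma(A_\gamma,c)\,s(c),
\]
and the coefficients also satisfy \eqref{e.g}. We set them equal to zero if $c$ is not in the list or $A$ is not a flux. Summing over $[s]$ by means of \eqref{e.dual}, we arrive at \eqref{e.contour} with
\[
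\rho(\gamma,\sigma;u)=\sum_{A\subset\gamma}\sigma_A\,\widehat g_\gamma(A,\partial\sigma\cap\gamma).
\]
The right side of \eqref{e.sumA} is at most $(C\ell^2)^ne^{|\gamma|}$. Hence $|\rho|\le2e^{-(\tau+1)|\gamma|}\le e^{-\tau|\gamma|}$ if $u_0$ is small. The symmetry in (i) holds because $\widehat g_\gamma(A,c)$ is proportional to $u^{|A|}$. Properties (ii) and (iii) hold by construction. \qed

\section{Stability of the contours and passing to the limit}\label{s.limit}

We first take the infinite volume limit, with bounds that are uniform in $\ell$.

\begin{proposition}\label{p.stable}
There exists $R$, depending only on $\theta$, such that the following holds with $\cD=\{u:\re u>R|u|^2\}$. For every large $\ell$ there is a holomorphic function $p(m,u)$ on $\cM\times\cD$ with
\begin{equation}\label{e.torus}
\big|\Xi(u)e^{-N^2p(m,u)}-1\big|\les e^{-N}+e^{-\frac32N^2\re u}.
\end{equation}
Moreover, there are coefficients $\alpha_j=\alpha_j(m,\ell)$, with $\alpha_0=0$ and $\alpha_1=1$, such that
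\begin{equation}\label{e.gev}
\Big|p(m,u)-\sum_{j<k}\alpha_ju^j\Big|\le C^{k+1}k!\,|u|^k,\qquad k\ge0.
\end{equation}
\end{proposition}

\subsubsection*{Proof of Proposition~\ref{p.stable}}

A \emph{contour} is a pair $Y=(\gamma,c)$, where $\gamma$ is a finite connected union of blocks in the plane and $c$ belongs to its list. On the torus, we use this name only for diameters less than $N/2$. Let $\sigma_Y$ be the configuration with $\partial\sigma_Y=c$ that equals $1$ far away, and put $\rho(Y;u)=\rho(\gamma,\sigma_Y;u)$. The \emph{holes} of $Y$ are the bounded components of the complement of $\gamma$, and its \emph{hull} is $\gamma$ with the holes filled. Let $I(Y)$ be the union of the holes on which $\sigma_Y=-1$.

Let $V$ be the interior of a finite union of blocks. We write $|\partial V|$ for the number of its blocks that touch the complement. Let $Z_V(u)$ be the sum of $\prod\rho(Y;\pm u)$ over the families of contours with disjoint supports and with hulls in $V$. The sign for $Y$ is $-$ exactly when $\gamma$ lies in an odd number of the sets $I(Y')$ of the family. Summing over the outermost contours and iterating, we obtain
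\begin{equation}\label{e.polymer}
Z_V(u)=\sum\prod_Y\zeta(Y;u),\qquad\zeta(Y;u)=\rho(Y;u)\frac{Z_{I(Y)}(-u)}{Z_{I(Y)}(u)},
\end{equation}
with the sum over the same families, provided that the denominators do not vanish. We call $Y$ \emph{stable at} $u$ if $|\zeta(Y;u)|\le e^{-(\tau-17)|\gamma|}$. When all contours of diameter at most $n$ are stable, the cluster expansion of the appendix applies to them. We denote their pressure by $p_n(u)$, and put $q_n=p_n-p_{n-1}$, so that $|q_n|\le\frac12e^{-n}$.

On the torus, we separate in \eqref{e.contour} the union $X_0$ of the components that are too large to be contours. This gives
\[
\Xi(u)=Z_\T(u)+Z_\T(-u)+\sum_{X_0\ne\emptyset}\ \sum_{\sigma:\,\partial\sigma\subset X_0}Z_{V_+}(u)Z_{V_-}(-u)\prod_{\gamma}\rho(\gamma,\sigma;u),
\]
where $V_\pm$ are the parts of the complement of $X_0$ on which $\sigma=\pm1$. Each component of $X_0$ has at least $N/2$ blocks, and at most $8|\gamma|$ blocks touch $\gamma$. Therefore, if $|Z_V(\pm u)|\les e^{a|V|+|\partial V|}$ for all $V\subset\T$ and some $a\in[-1,1]$, then
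\begin{equation}\label{e.big}
|\Xi(u)-Z_\T(u)-Z_\T(-u)|\les e^{aN^2-N}.
\end{equation}

\medskip\noindent\emph{Step 1: contours of diameter at most $n$ are stable for $|u|\le u_0/n$.}
Suppose this is known for all $k<n$. The Schwarz lemma, applied to each $q_k(u)-q_k(-u)$, gives for $|u|\le u_0/n$
\[
|p_{n-1}(u)-p_{n-1}(-u)|\le\sum_{k<n}ke^{-k}\frac{|u|}{u_0}\le\frac1n.
\]
If $Y$ has diameter $n$, then $|I(Y)|\le n|\gamma|$, $|\partial I(Y)|\le8|\gamma|$, and all contours in $I(Y)$ have smaller diameter. By \eqref{e.kp}, the ratio in \eqref{e.polymer} is well defined and at most $e^{17|\gamma|}$ in modulus. This closes the induction.

By Cauchy's estimates and the maximum principle, at any $u$ where the contours of diameter at most $n$ are stable,
\begin{equation}\label{e.taylor}
\Big|q_n(u)-\sum_{j<k}\frac{q_n^{(j)}(0)}{j!}u^j\Big|\le(k+1)e^{-n}\Big(\frac{n|u|}{u_0}\Big)^k.
\end{equation}
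We define $\alpha_j=\sum_nq_n^{(j)}(0)/j!$, which is holomorphic in $m$. At such $u$ we then have
\begin{equation}\label{e.second}
p_n(u)=\alpha_0+\alpha_1u+O(|u|^2+ne^{-n}).
\end{equation}

\medskip\noindent\emph{Step 2: the values of $\alpha_0$ and $\alpha_1$.}
Take $u=y/N^2$ with $|y|\le1$. For large $N$, all contours on the torus are stable at $\pm u$. By \eqref{e.kp}, \eqref{e.big} and \eqref{e.second},
\[
\Xi(y/N^2)=e^{N^2\alpha_0}\big(2\cosh(\alpha_1y)+o(1)\big),\qquad N\to\infty,
\]
uniformly in $y$. Since $\Xi(0)\to2$ and $|\alpha_0|<1$, we have $\alpha_0=0$. For real $m$, we compare the second derivatives at $y=0$ and use \eqref{e.corr} and \eqref{e.two}:
\[
\alpha_1^2=\lim_{N\to\infty}\frac1{(N^2\ell^2M)^2}\sum_{x\ne x'}\la\sigma_x\sigma_{x'}\ra_\T=1.
\]
Thus $\alpha_1\equiv1$ or $\alpha_1\equiv-1$ on $\cM$. As $\Xi$ is even in $u$, we may replace $u$ by $-u$ in all the weights if necessary, and assume that $\alpha_1=1$.

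\medskip\noindent\emph{Step 3: all contours are stable for $u\in\cD$.}
Let $n_0=\lfloor u_0/|u|\rfloor$, and call a contour \emph{large} if its diameter exceeds $n_0$. The other contours are stable at $\pm u$ by Step 1. Suppose that the contours of diameter at most $n$ are stable at $u$, for some $n\ge n_0$. Put $a=\re p_n(u)$ and $\Delta=a-\re p_{n_0}(-u)$. Since $|u|<1/R$, \eqref{e.second} shows that for large $R$
\begin{equation}\label{e.Delta}
\Delta\ge1.9\re u,\qquad e^{-\Delta/10}+e^{-n_0}\le1.
\end{equation}
We claim that
\begin{equation}\label{e.minus}
|Z_V(-u)|\le e^{a|V|+|\partial V|}
\end{equation}
for every planar $V$ that has no room for contours of diameter greater than $n$.

We argue by induction on $|V|$. In $Z_V(-u)$, fix the outermost large contours, and let $V'$ be the part of $V$ outside their hulls. No contour in $V'$ is large, so by \eqref{e.kp} the sum over the contours in $V'$ is at most $e^{(a-\Delta)|V'|+|\partial V'|}$ in modulus. A hole $H$ contributes $Z_H(\pm u)$, which is bounded by $e^{a|H|+|\partial H|}$, either by \eqref{e.kp} or by induction. Hence
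\begin{equation}\label{e.ext}
|Z_V(-u)|\le e^{a|V|+|\partial V|}\sum e^{-\Delta|V'|}\prod_Ye^{-(\tau-9)|\gamma|},
\end{equation}
where the sum runs over the families of large contours with disjoint hulls in $V$. On the other hand,
\begin{equation}\label{e.kraft}
\sum e^{-\Delta|V'|/10}\prod_Ye^{-(\tau-10)|\gamma|}\le1.
\end{equation}
To see this, pick a block. Either it belongs to $V'$ and carries the factor $e^{-\Delta/10}$, or it belongs to the hull of a large contour, and the factors of all such contours add up to at most $e^{-n_0}$. Remove the block or the hull, respectively, and repeat, using \eqref{e.Delta}. This proves \eqref{e.kraft}, and with it \eqref{e.minus}.

For a contour of diameter $n+1$, \eqref{e.minus} and \eqref{e.kp} bound the ratio in \eqref{e.polymer} by $e^{16|\gamma|}$. By induction on $n$, all contours are stable at $u$.

\medskip\noindent\emph{Step 4: conclusion.}
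The series $p=\sum_nq_n$ converges uniformly on $\cM\times\cD$, and summing \eqref{e.taylor} over $n$ gives \eqref{e.gev}. With $a=\re p$, the bounds \eqref{e.minus} and \eqref{e.ext} hold also for $V\subset\T$, up to a constant factor, so \eqref{e.big} applies. By \eqref{e.kp}, $Z_\T(u)=e^{N^2p}(1+O(e^{-N}))$. Finally, on the torus a hull has at most $N|\gamma|/2$ blocks, so that $\sum_Y|\gamma|\ge2(N^2-|V'|)/N$. By \eqref{e.ext} and \eqref{e.kraft},
\[
|Z_\T(-u)|\les e^{aN^2}\max\exp\Big\{-0.9\Delta|V'|-\sum_Y|\gamma|\Big\}\le e^{aN^2-\min(0.9\Delta N^2,\,2N)}.
\]
These estimates give \eqref{e.torus}. \qed

\subsubsection*{The limit at real mass}

\begin{lemma}\label{l.exist}
The limit \eqref{e.F} exists, locally uniformly in $\xi>0$.
\end{lemma}

\begin{proof}
Given $\eps$, choose $\ell$ with $\eps\ell\in(L,2L)$, and let $h=\eps^2\xi/M$. Let $\Lambda$ be a square of faces of side $\lfloor T/\eps\rfloor$, with $T$ large, and let $\#\Lambda$ be its cardinality. By the FKG and GHS inequalities, the truncated two-point function is nonnegative and decreases when nonnegative fields are added. Switching on the field outside $\Lambda$ therefore raises the magnetization at $x\in\Lambda$ by at most $h\sum_{y\notin\Lambda}(\la\sigma_x\sigma_y\ra^+-M^2)$. Integrating in $h$, we get
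\[
0\le P(\beta,h)-P(\beta,0)-\frac{1}{\#\Lambda}\log\Big\la e^{h\sum_{x\in\Lambda}\sigma_x}\Big\ra^+
\le\frac{h^2}{\#\Lambda}\sum_{x\in\Lambda,\,y\notin\Lambda}\big(\la\sigma_x\sigma_y\ra^+-M^2\big).
\]
By \eqref{e.two} and \eqref{e.onsager}, the summand is at most $CM^2(\eps|x-y|)^{-1/4}e^{-c\eps|x-y|}$. The right side is thus $O(\eps^2\xi^2/T)$, and it suffices to prove, for fixed $T$, the convergence of
\[
\Big\la e^{h\sum_{x\in\Lambda}\sigma_x}\Big\ra^+=(\cosh h)^{\#\Lambda}\sum_{n\ge0}(\tanh h)^n\sum_{A\subset\Lambda,\,|A|=n}\la\sigma_A\ra^+.
\]
The prefactor tends to $1$. Each term of the series is a Riemann sum, which converges by \eqref{e.pt} and dominated convergence. The bounds \eqref{e.onsager} and \eqref{e.sumA} provide the domination, both for each term and for the series. The convergence is locally uniform by convexity in $\xi$.
\end{proof}

\subsection*{Proof of Theorem~\ref{t.main}}

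Choose $\theta$ with $\Theta<2\theta+\pi/2$. For real $m\in\cM$ and real $u\in\cD$, let $\tanh h=t$. By \eqref{e.corr} and \eqref{e.torus},
\[
p(m,u)=\ell^2\big[P(\beta,h)-P(\beta,0)-\log\cosh h\big].
\]
As $\ell\to\infty$, we have $hM/\eps^2\to u/m^2$ and $\ell^2h^2\to0$. By Lemma~\ref{l.exist}, $p(m,u)\to m^2F(u/m^2)$. The functions $p$ are uniformly bounded, and the real points form a set of uniqueness in $\cM\times\cD$. By Vitali's theorem, they converge locally uniformly to a holomorphic function $p_\infty$ on $\cM\times\cD$.

Consider $m^{-2}p_\infty(m,m^2\xi)$ as a function of $(\log m,\log\xi)$ on the set
\[
\{\log m\in\log\cM,\quad 2\log m+\log\xi\in\log\cD\}.
\]
This set is convex, because $\log\cM$ is a rectangle and $\log\cD=\{a+ib:\ |b|<\pi/2,\ a<\log(R^{-1}\cos b)\}$. At real points the function equals $F(\xi)$, so its derivative in $m$ vanishes identically. By convexity it is a function of $\log\xi$ alone, and it continues $F$ to the projection of the set. This projection contains $\{0<|\xi|<r,\ |\arg\xi|<\Theta\}$ for some $r>0$.

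For fixed $m$, the coefficients $\alpha_j$ are bounded in $\ell$. Passing to a subsequence in \eqref{e.gev}, we obtain \eqref{e.gevrey} for $m^2\xi\in\cD$, with $a_j=m^{2j-2}\lim\alpha_j$ and a constant independent of $m$. Asymptotic expansions on overlapping sectors coincide, so the $a_j$ do not depend on $m$. They are real because $F$ is real for $\xi>0$. \qed

\section{Proof of the result on the imaginary part}\label{s.cut}

We now prove Theorem~\ref{t.cut}. Since the $a_j$ are real, \eqref{e.gevrey} gives $|\im F(e^{i\pi}\xi)|\le C^{k+1}k!\,\xi^k$. Optimizing in $k$ shows that the upper limit is negative.

To show that it is finite, fix a real $m\in\cM$ and put $f(u)=m^2F(u/m^2)$. Then $f(u)=u+O(|u|^2)$ for $|\arg u|\le\pi$. Suppose that, for some $b>0$,
\begin{equation}\label{e.hyp}
|\im f(e^{i\pi}u)|\le e^{-b/u}\quad\text{for all small }u>0.
\end{equation}
We will bound $b$ from above. Consider the normalized magnetization on the torus at zero field,
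\[
\mathcal X=\frac1{N^2\ell^2M}\sum_x\sigma_x.
\]
We estimate $\Pb(|\mathcal X|\le1-\delta)$ from both sides. Here $\delta>0$ is small, $N$ is large depending on $\delta$ and $b$, and $\ell$ is large depending on $N$.

\subsubsection*{The upper bound}

Let $\varphi(w)=\E e^{Nw\mathcal X}$ and $h=w/(N\ell^2M)$. By \eqref{e.corr},
\[
\varphi(w)=(\cosh h)^{N^2\ell^2}\,\Xi(\ell^2M\tanh h)/\Xi(0).
\]
As $\ell\to\infty$, the first factor tends to $1$, the argument of $\Xi$ tends to $w/N$, and $p(m,\cdot)\to f$. On the segment $\Gamma=\{\re w=1/2,\ |\im w|\le2/\delta\}$ we have $w/N\in\cD$, so \eqref{e.torus} gives
\begin{equation}\label{e.phi}
\big|\varphi(w)-e^{N^2f(w/N)}/\Xi(0)\big|\le C_\delta e^{-N/4},\qquad w\in\Gamma.
\end{equation}
Recall that $\Xi(0)\ge1$, and note that $N^2f(w/N)=Nw+O(\delta^{-2})$ for $|w|\le3/\delta$, $|\arg w|\le\pi$.

For $0\le a\le1-\delta$, we have the Gaussian integral
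\[
\E\,e^{-N(\mathcal X-a)^2/(2\delta^2)}=\frac{\delta\sqrt N}{i\sqrt{2\pi}}\int_{\re w=1/2}e^{N(\delta^2w^2/2-aw)}\varphi(w)\,dw.
\]
Outside $\Gamma$ we use $|\varphi(w)|\le\varphi(1/2)\le C_\delta e^{N/2}$, so this part contributes at most $C_\delta e^{-N}$. The error in \eqref{e.phi} contributes at most $C_\delta e^{-N/5}$.

In the remaining integral, Theorem~\ref{t.main} allows us to move $\Gamma$ to the line $\re w=-1/\delta$, going around the cut $[-1/\delta,0]$. The integrand is bounded by $C_\delta\exp\{N\re(\delta^2w^2/2+(1-a)w)\}$. This is at most $C_\delta e^{-N}$ on the two horizontal sides, and $C_\delta e^{-N/2}$ on the left side. By \eqref{e.hyp}, the jump of the integrand at $w=-y$, $0<y\le1/\delta$, is at most
\[
C_\delta N^2\exp\Big\{-\frac{N\delta y}2-\frac{bN}y\Big\}\le C_\delta N^2e^{-N\sqrt{2b\delta}}.
\]
We integrate over $a\in[0,1-\delta]$ and use the symmetry of $\mathcal X$ to conclude that
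\begin{equation}\label{e.upper}
\Pb(|\mathcal X|\le1-\delta)\le C_\delta N^3\big(e^{-N/5}+e^{-N\sqrt{2b\delta}}\big).
\end{equation}

\subsubsection*{The lower bound}

We use the Edwards--Sokal coupling. Let $Q$ be a square of side $\lceil2\sqrt\delta N\rceil$ blocks, and $3Q$ the concentric square that is three times larger. Let $\mathcal C$ be the decreasing event that a dual-open circuit in $3Q$ surrounds $Q$. It is implied by dual crossings of $O(\sqrt\delta N)$ rectangles of size $3\ell\times\ell$ or $\ell\times3\ell$. By the crossing estimate of the appendix and the FKG inequality,
\[
\Pb(\mathcal C)\ge e^{-C_1\sqrt\delta N},
\]
where $C_1$ does not depend on $\delta$, $N$, $\ell$ or $b$.

The quantity $\E[\sigma_x\sigma_y|\mathcal C]$ is the conditional probability that $x$ and $y$ are connected. It is at most $\la\sigma_x\sigma_y\ra_\T$ by the FKG inequality, and it vanishes if one face is in $Q$ and the other is outside $3Q$. By \eqref{e.two} and \eqref{e.onsager},
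\[
\E[\mathcal X^2|\mathcal C]\le1-8\delta(1-36\delta)+o(1)\le1-4\delta,
\]
where $o(1)\to0$ as $N\to\infty$, uniformly in $\ell$. Markov's inequality now gives
\begin{equation}\label{e.lower}
\Pb(|\mathcal X|\le1-\delta)\ge2\delta\,e^{-C_1\sqrt\delta N}.
\end{equation}

Choose $\delta$ with $C_1\sqrt\delta<1/5$. Comparing \eqref{e.upper} and \eqref{e.lower} as $N\to\infty$, we find $2b\le C_1^2$. The upper limit in Theorem~\ref{t.cut} is therefore finite. In particular, $F(e^{i\pi}\xi)$ and $F(e^{-i\pi}\xi)$ do not coincide. If $\sum a_j\xi^j$ converged, then Watson's theorem would identify $F$ with its sum, which is single-valued. So the series diverges. \qed

\appendix

\section{Near-critical estimates and the cluster expansion}

We use the GKS, GHS and FKG inequalities, the Edwards--Sokal coupling, and the convergence of even correlations on large tori to those of the plus state; see \cite{fv} and the references there. We also need three facts about the near-critical model at real $\eps\in(0,1]$. In the first two, $L$ is arbitrary, $\eps d\le2L$, and the constants depend only on $L$. They follow from \cite{dhn,dgp,dm}.

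First, in the random cluster representation, a $3d\times d$ rectangle is crossed in the long direction by a dual-open path with probability at least $c>0$, for any boundary condition at distance $d$.

Second, the magnetization at the center of a square of side $d$ with plus boundary condition is at most $Cd^{-1/8}$. By the GKS inequality, $\la\sigma_A\ra$ increases if we fix all spins to be $+1$ outside separated squares of side comparable to $\ell_x$ around the faces $x\in A$. Hence, for $\eps\ell\le2L$,
\begin{equation}\label{e.onsager}
\la\sigma_A\ra_\T,\ \la\sigma_A\ra^+\le\prod_{x\in A}C\ell_x^{-1/8}.
\end{equation}

Third, by the theorem of Palmer and Tracy \cite{pt}, see also \cite{park}, the limit
\begin{equation}\label{e.pt}
\lim_{\eps\downarrow0}M^{-n}\la\sigma_{\lfloor y_1/\eps\rfloor}\cdots\sigma_{\lfloor y_n/\eps\rfloor}\ra^+
\end{equation}
exists for almost every $(y_1,\dots,y_n)\in\mathbb R^{2n}$.

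Finally, we recall the cluster expansion \cite{kp}, see also \cite[Chapters 5 and 7]{fv}. Consider a gas of contours with disjoint supports, at most $16^{|\gamma|}$ contours for each support, and translation invariant complex weights satisfying $|\zeta(Y)|\le e^{-(\tau-17)|\gamma|}$. If $\tau$ is a large enough absolute constant, the partition function is the exponential of an absolutely convergent sum over clusters. The clusters of total size at least $k$ whose hulls contain a given block have total absolute weight at most $e^{-\tau k/2}$.

Restrict the gas to diameters at most $n\le\infty$. Let $\mathcal Z_V$ be its partition function in $V$, and $p_n$ the sum of the cluster weights per block in the plane, with $p_0=0$. Then
\begin{equation}\label{e.kp}
|p_n-p_{n-1}|\le\tfrac12e^{-n},\qquad\big|\log\mathcal Z_V-|V|p_n\big|\le|\partial V|.
\end{equation}
For $V\subset\T$, one adds $e^{-N}$ to the second bound, to account for the clusters of size at least $N/2$. The pressures $p_n$ are holomorphic in any parameters on which the weights depend holomorphically. We fix $\tau$ so large that these statements hold, together with the bounds on sums over connected sets used in \eqref{e.big} and \eqref{e.kraft}.

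\begin{thebibliography}{99}\small

\bibitem{andreev} A.~F. Andreev, Singularity of thermodynamic quantities at a first order phase transition point, Sov. Phys. JETP 18 (1964).

\bibitem{balaban} T. Ba{\l}aban, Regularity and decay of lattice Green's functions, Comm. Math. Phys. 89 (1983).

\bibitem{bi} C. Borgs and J.~Z. Imbrie, A unified approach to phase diagrams in field theory and statistical mechanics, Comm. Math. Phys. 123 (1989).

\bibitem{callan} C.~G. Callan and S. Coleman, Fate of the false vacuum. II, Phys. Rev. D 16 (1977).

\bibitem{cimasoni} D. Cimasoni, A generalized Kac--Ward formula, J. Stat. Mech. (2010), P07023.

\bibitem{dgp} H. Duminil-Copin, C. Garban and G. Pete, The near-critical planar FK-Ising model, Comm. Math. Phys. 326 (2014).

\bibitem{dhn} H. Duminil-Copin, C. Hongler and P. Nolin, Connection probabilities and RSW-type bounds for the two-dimensional FK Ising model, Comm. Pure Appl. Math. 64 (2011).

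\bibitem{dm} H. Duminil-Copin and I. Manolescu, Planar random-cluster model: scaling relations, Forum Math. Pi 10 (2022).

\bibitem{ems} J.-P. Eckmann, J. Magnen and R. S\'en\'eor, Decay properties and Borel summability for the Schwinger functions in $P(\Phi)_2$ theories, Comm. Math. Phys. 39 (1975).

\bibitem{fisher} M.~E. Fisher, The theory of condensation and the critical point, Physics 3 (1967).

\bibitem{fz} P. Fonseca and A. Zamolodchikov, Ising field theory in a magnetic field: analytic properties of the free energy, J. Stat. Phys. 110 (2003).

\bibitem{fp} S. Friedli and C.-\'E. Pfister, On the singularity of the free energy at a first order phase transition, Comm. Math. Phys. 245 (2004).

\bibitem{fv} S. Friedli and Y. Velenik, \emph{Statistical Mechanics of Lattice Systems}, Cambridge University Press, 2017.

\bibitem{gkr} Y. Gu, T. Komorowski and L. Ryzhik, The Schr\"odinger equation with spatial white noise: the average wave function, J. Funct. Anal. 274 (2018).

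\bibitem{hardy} G.~H. Hardy, \emph{Divergent Series}, Oxford University Press, 1949.

\bibitem{isakov} S.~N. Isakov, Nonanalytic features of the first order phase transition in the Ising model, Comm. Math. Phys. 95 (1984).

\bibitem{klm} W. Kager, M. Lis and R. Meester, The signed loop approach to the Ising model: foundations and critical point, J. Stat. Phys. 152 (2013).

\bibitem{kp} R. Koteck\'y and D. Preiss, Cluster expansion for abstract polymer models, Comm. Math. Phys. 103 (1986).

\bibitem{langer} J.~S. Langer, Theory of the condensation point, Ann. Physics 41 (1967).

\bibitem{lis} M. Lis, Phase transition free regions in the Ising model via the Kac--Ward operator, Comm. Math. Phys. 331 (2014).

\bibitem{pt} J. Palmer and C. Tracy, Two-dimensional Ising correlations: convergence of the scaling limit, Adv. in Appl. Math. 2 (1981).

\bibitem{park} S.~C. Park, Massive scaling limit of the Ising model: subcritical analysis and isomonodromy, preprint, 2018.

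\bibitem{penrose} O. Penrose, Metastable decay rates, asymptotic expansions, and analytic continuation of thermodynamic functions, J. Stat. Phys. 78 (1995).

\bibitem{pfister} C.-\'E. Pfister, On the nature of isotherms at first order phase transitions for classical lattice models, Ensaios Mat. 9 (2005).

\bibitem{ss} R.~H. Schonmann and S.~B. Shlosman, Wulff droplets and the metastable relaxation of kinetic Ising models, Comm. Math. Phys. 194 (1998).

\bibitem{smirnov} S. Smirnov, Conformal invariance in random cluster models. I, Ann. of Math. 172 (2010).

\bibitem{voloshin} M.~B. Voloshin, Decay of false vacuum in $(1+1)$ dimensions, Sov. J. Nucl. Phys. 42 (1985).

\bibitem{zahradnik} M. Zahradn\'{\i}k, An alternate version of Pirogov--Sinai theory, Comm. Math. Phys. 93 (1984).

\end{thebibliography}

\end{document}
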